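# The hyperkähler resolution conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ruan's conjecture that the Chen–Ruan cohomology ring of a holomorphic symplectic orbifold is isomorphic to the cohomology ring of a hyperkähler resolution. In the algebraic case the isomorphism is an algebraic cycle. It identifies the stringy Chow ring of Abramovich–Graber–Vistoli with the Chow ring of the resolution, and it proves the motivic conjecture of Fu–Tian–Vial. No classification of singularities is used.

## 1. Introduction

An *orbifold* is a smooth separated Deligne–Mumford stack $\mathcal X$ of finite type over $\mathbb C$ with trivial generic stabilizer. Let $X$ be its coarse space, $I=\{(x,g)\}$ its inertia stack, and $\iota$ the involution $g\mapsto g^{-1}$. The stack $I^2=\{(x,g_1,g_2,g_3):g_1g_2g_3=1\}$ has three maps $e_j$ to $I$. The stringy product [CR, AGV] on the cohomology or Chow group of $I$, graded with the age shift, is
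$$\alpha\star\beta=\iota_*e_{3*}\big(e_1^*\alpha\cdot e_2^*\beta\cdot e(R)\big).$$
Here $e(R)$ is the top Chern class of the obstruction bundle. Let $N$ be the normal bundle of $I^2\to\mathcal X$, and $T_{g,\alpha}$ the $e^{2\pi i\alpha}$-eigenbundle of $g$ on the tangent bundle. By [JKK],
$$R+N=\sum_{j=1}^3\ \sum_{0\le\alpha<1}\alpha\,T_{g_j,\alpha}\quad\text{in rational K-theory.}\tag{1}$$

Ruan [Ru] conjectured that this ring is the cohomology ring of any hyperkähler crepant resolution of $X$. Fu, Tian and Vial [FTV] conjectured the same for Chow rings and Chow motives. We prove these conjectures.

**Theorem A.** *Let $\mathcal X$ be an orbifold with a nondegenerate 2-form, and let $\pi:Y\to X$ be a projective crepant resolution. There is a cycle $\Phi$ on $I\times_XY$, with coefficients in $\overline{\mathbb Q}$, that induces isomorphisms of graded rings*
$$CH^*_{\rm orb}(\mathcal X)_{\overline{\mathbb Q}}\cong CH^*(Y)_{\overline{\mathbb Q}},\qquad H^*_{\rm CR}(\mathcal X,\overline{\mathbb Q})\cong H^*(Y,\overline{\mathbb Q}).$$
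*If $X$ is projective, $\Phi$ is an isomorphism $h_{\rm orb}(\mathcal X)\cong h(Y)$ of algebra objects in Chow motives.*

**Theorem B.** *Let $\mathcal X$ be a compact effective complex analytic orbifold with local groups in $SL$. Let $Y\to X$ be a crepant resolution that is Kähler and holomorphic symplectic. Then $H^*_{\rm CR}(\mathcal X,\mathbb C)\cong H^*(Y,\mathbb C)$ as graded rings.*

For projective global quotients, Theorem A and the stringy Chern character of [JKK] also give the K-theoretic hyperkähler resolution conjecture, in the form stated in [FTV].

**Previous results.** The additive statement is known in general [Ya]. The multiplicative statement was known in the following cases.

- In cohomology, for linear quotients $V/G$ (Ginzburg–Kaledin [GK]). Torus-equivariant refinements for complex reflection groups are in [Va, BS].
- In cohomology, for Hilbert schemes of K3 and abelian surfaces (Lehn–Sorger [LS], Fantechi–Göttsche [FG], Uribe [Ur]).
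- Motivically, for these Hilbert schemes, generalized Kummer varieties, and surfaces [FTV, FT].

Floccari and Fu [FF, Remark 1.3] announce forthcoming work of C. Nicol that proves the motivic statement for their hyper-Kummer construction "in a more general context". I have not seen that work. Recent results on the quantum-corrected conjecture, which is not treated here, concern Hilbert–Chow morphisms [Ne] and ADE orbifolds [LP].

**Outline.** In §3 we construct $\Phi$ from Hochschild cochains of a quantization. The idea of using Hochschild cohomology is due to Ginzburg and Kaledin. Multiplicativity cannot be checked on open charts, because $e(R)$ is invisible there when $R$ has positive rank.

In §4 we therefore prove a universal formula for the product of $Y$, with one characteristic class for each type of singularity. In §5 we compute these classes for singularities with a symplectic torus action. Without such an action one constant remains, which no chart detects. In §6 we compute it on a non-Hausdorff test space.

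### Results we quote

Let $G\subset Sp(V)$ be finite and let $\pi:Y\to V/G$ be a projective crepant resolution. A *reflection* is an element whose fixed space has codimension two.

**(E1)** The variety $Y$ is symplectic, $\pi$ is semismall, and $G$ is generated by reflections [Ve, Ka]. The exceptional divisors correspond to the conjugacy classes of reflections, and as valuations they do not depend on $Y$ [IR]. The dimension of $H^*(\pi^{-1}(0))$ is the number of conjugacy classes of $G$ [GK, Theorem 1.2].

**(E2)** A deformation quantization of a holomorphic or algebraic symplectic manifold has a natural period in $H^2(-,\mathbb C)[[\hbar]]$. If $H^1(\mathcal O)=H^2(\mathcal O)=0$, the period determines the quantization up to isomorphism [NT, §5], [BK, Theorem 1.8].

Call an irreducible component $C$ of a fibre of $\pi$ over a codimension two stratum a *Kleinian curve*. Put $\epsilon(C)=m_C/|\Gamma|$, where $\Gamma\subset SL_2$ is the stabilizer and $m_C$ is the multiplicity of $C$ in the fundamental cycle.

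**(E3)** The $G$-invariants of the Weyl algebra of $V$ are isomorphic, as a filtered quantization, to the global sections of the quantization of $Y$ whose parameter takes the value $\epsilon(C)$ on each Kleinian curve [Lo, §3], [LMM, Proposition 5.3.1]. If $V^G=0$, the isomorphism is unique [Lo, Proposition 3.5].

**(E4)** Let $W$ be a simple algebra over a field of characteristic zero, $G$ a finite group of outer automorphisms, and $B=W^G$. Then $W$ is finitely generated projective over $B$ on both sides, $B$ is Morita equivalent to $W\rtimes G$, and $W\otimes_BW\cong W\rtimes G$ [Mo, Chapter 2].

**Conventions.** Until the end of §7, Chow groups $A_*$ and cohomology have coefficients in $\Bbbk=\mathbb C((\hbar))$. We identify the Chow groups of a stack and its coarse space by push-forward. Equivariant classes are defined by finite-dimensional Borel constructions [EG]. Sheaves live in the analytic topology. Quotient maps by finite groups are denoted by $p$.

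## 2. Resolved orbifolds

A *resolved orbifold* is an orbifold with a projective crepant resolution, such that each stabilizer preserves some symplectic form on the tangent space. No global form is required. A *linear model* $(V,G,Y)$ is a resolved orbifold with $\mathcal X=[V/G]$ and $G\subset GL(V)$. It is a *type* if $V^G=0$.

Since $X$ is $\mathbb Q$-factorial, there is an exceptional divisor $D$ with $-D$ relatively ample. Hence
$$Y=\operatorname{Proj}\bigoplus_{m\ge0}\{f\in\mathcal O_X:\operatorname{ord}_Ef\ge m\operatorname{mult}_ED\text{ for all exceptional }E\}.\tag{2}$$
By (E1), $Y$ is thus determined by $\mathcal X$ and by integers attached to the reflections.

**Lemma 2.1.** *Near the centre of any linearizing analytic chart, a resolved orbifold is a linear model. Every linear model is the product of a type with $V^G$. If $G=G_1\times G_2$ acts factorwise on $V_1\oplus V_2$, then $Y$ is a product.*

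*Proof.* In a linear chart, the valuations in (2) are homogeneous and are pulled back from $(V/V^G)/G$. So the algebra in (2) is a flat pull-back of a homogeneous algebra on $(V/V^G)/G$. Finite generation of this algebra and smoothness of its Proj hold over the origin by faithful flatness, and everywhere by homogeneity.

In the product case $D=D_1+D_2$. The types at generic points of $V_2$ and $V_1$ give resolutions $Y_1$ and $Y_2$. The divisor $-D$ is relatively ample on $Y_1\times Y_2$, so (2) gives $Y=Y_1\times Y_2$. ∎

By (2), the connected group $L=GL(V)^G$ acts on $Y$. It acts transitively on the invariant symplectic forms on $V$, because these form a connected set in which every orbit is open.

A subgroup $H\subset G$ is *parabolic* if it is the stabilizer of a vector. Let $V_H$ be the invariant complement of $V^H$. Let $\tau_H$ be the type at a generic point of $V^H$; its vector space is $V_H$. Its product with $V^H$ is a resolution $Y_H$ of $V/H$, defined by the multiplicities of $D$ at the reflections in $H$.

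The age of $g$ is $a(g)=\frac12\operatorname{codim}V^g$. For a resolved orbifold of dimension $d$, let $I_a\subset I$ be the locus of age $a$ and $f:I\to X$ the projection. Put
$$\mathcal R=R\pi_*\Bbbk_Y,\qquad \mathcal I=\bigoplus_af_*\Bbbk_{I_a}[-2a].$$
In a chart, $\mathcal I=\big(\bigoplus_gp_*\Bbbk_{V^g}[-2a(g)]\big)^G$. Verdier duality gives
$$\operatorname{Hom}(\mathcal I,\mathcal R[i])=\bigoplus_aH^{BM}_{2(d-a)-i}(I_a\times_XY),\tag{3}$$
compatibly with composition of correspondences; see [dCM].

By semismallness, $\dim I_a\times_XY\le d-a$. So (3) vanishes for $i<0$, and a morphism $\mathcal I\to\mathcal R$ is the same as a linear combination of the components of dimension $d-a$. The analogous statements hold for any two of $\mathcal I,\mathcal R,\Bbbk_X$, and over any open set.

Whenever negative Ext sheaves vanish in this way, morphisms in the derived category can be constructed and compared locally. We write $\pi_*:\mathcal R\to\Bbbk_X$ for the trace. It is the unique morphism that is the identity over $X^{\rm reg}$.

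## 3. The correspondence

### 3.1. Quantizing the resolution

Let a finite group $G$ act faithfully and symplectically on a complex symplectic manifold $P$. Let $\mathcal W^0$ be an equivariant quantization of $P$ over $\mathbb C[[\hbar]]$. Assume that near each point it is isomorphic, equivariantly for the stabilizer, to the Moyal quantization of a linear action. Let $\pi:Y\to X=P/G$ be a locally projective crepant resolution.

**Proposition 3.1.** *There is a quantization $\mathcal A^0$ of $Y$, together with an isomorphism to $(p_*\mathcal W^0)^G$ over $X^{\rm reg}$, whose period is $\hbar\epsilon(C)$ on every Kleinian curve $C$. It is unique up to unique isomorphism, and $R\pi_*\mathcal A^0=(p_*\mathcal W^0)^G$.*

*Proof.* Local existence follows from (E3) and Lemma 2.1. Indeed, the isomorphism in (E3) is unique, so it respects parity and gives an isomorphism of Rees algebras with $\deg\hbar=2$. Algebraic formal quantizations of smooth varieties, and their isomorphisms, are locally given by differential operators. They can therefore be analytified.

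Let $U\subset X$ be the quotient of a small ball. Then $H^{>0}(\pi^{-1}U,\mathcal O)=0$ and $\mathcal O(\pi^{-1}U)=\mathcal O(U^{\rm reg})$. By induction modulo $\hbar^m$ and passage to the limit,
$$H^{>0}(\pi^{-1}U,\mathcal A^0)=0,\qquad \mathcal A^0(\pi^{-1}U)=\mathcal A^0(U^{\rm reg}).$$
Sections of $(p_*\mathcal W^0)^G$ also extend uniquely from $U^{\rm reg}$. This proves the last assertion.

The space $H^2(\pi^{-1}U,\mathbb C)$ is spanned by exceptional divisors, since $H^2(\mathcal O)=0$ and $X$ is $\mathbb Q$-factorial. Cartan matrices are definite, so a class in this space is determined by its values on Kleinian curves. By (E2), any two candidates for $\mathcal A^0$ are isomorphic over $\pi^{-1}U$.

Over $U^{\rm reg}$, such an isomorphism differs from the prescribed one by an automorphism that is the identity modulo $\hbar$. Since $H^1(U^{\rm reg},\mathbb C)=0$, this automorphism is $\exp(\operatorname{ad}b)$ for a section $b$. The section extends to $\pi^{-1}U$, so we can correct the isomorphism. The corrected isomorphism is unique by density, and the local quantizations glue. ∎

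We write $\mathcal W$ and $\mathcal A$ for these sheaves with $\hbar$ inverted. Put $\mathcal A_X=(p_*\mathcal W)^G=R\pi_*\mathcal A$.

### 3.2. Hochschild cochains

For a $\Bbbk$-algebra $B$ and a sheaf $\mathcal M$ of $B$-bimodules, let $C(B,\mathcal M)$ be the complex of sheaves of normalized Hochschild cochains. Call $B$ *smooth* if it has a finite resolution by finitely generated projective bimodules. In that case $C(B,\mathcal M)$ is functorially homotopy equivalent to a bounded complex of summands of finite sums of copies of $\mathcal M$.

A homomorphism from a smooth algebra $B$ to $\Gamma(X,\mathcal A_X)$ therefore gives a morphism
$$\Psi_B:\ \mathcal R\longrightarrow R\pi_*C(B,\mathcal A)\ \xleftarrow{\ \sim\ }\ C(B,\mathcal A_X).\tag{4}$$
The first arrow comes from the unit $\Bbbk_Y\to C(B,\mathcal A)$. Both arrows respect cup products. So $\Psi_B$ is a morphism of algebra objects in the derived category, and it is natural in $B$.

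We use $B=W^G$, where $W$ is either a polynomial Weyl algebra or the algebra of algebraic differential operators on a smooth connected affine variety, with scalars extended to $\Bbbk$. The action of $G$ is induced by a faithful action on the vector space or variety, so it is outer. We write it as $b\mapsto b\circ g$. The algebra $W\otimes W^{\rm op}$ is noetherian of finite global dimension. By (E4), both $W$ and $B$ are smooth.

For a sheaf $\mathcal M$ of $W$-bimodules, let $\mathcal M_g$ be $\mathcal M$ with the right action twisted by $g$. Restriction of cochains is a quasi-isomorphism
$$\bigoplus_{g\in G}C(W,\mathcal M_g)\ \xrightarrow{\ \sim\ }\ C(B,\mathcal M).\tag{5}$$
Indeed, by (E4) both sides compute $R\operatorname{Hom}_{W\otimes W^{\rm op}}(W\otimes_BW,\mathcal M)$.

For $\mathcal M=\mathcal W$, the map (5) is multiplicative for the products $C(W,\mathcal W_g)\otimes C(W,\mathcal W_h)\to C(W,\mathcal W_{gh})$ given by
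$$(\varphi\psi)(b_1,\dots,b_{i+j})=\varphi(b_1,\dots,b_i)*\psi(b_{i+1}\circ g,\dots,b_{i+j}\circ g).$$

### 3.3. The Weyl algebra

Take a linear model with an invariant symplectic form $\omega$. Let $W$ be the Weyl algebra of $V$ and $\mathcal W$ the Moyal sheaf. Restricting cochains to linear functions and antisymmetrizing gives the usual quasi-isomorphism from $C(W,\mathcal W_g)$ to the Koszul complex
$$\mathcal K_g=\Lambda^\bullet V\otimes\mathcal W$$
of the commuting operators $f\mapsto \ell*f-f*(\ell\circ g)$, for $\ell\in V^*$. The product $\mathcal K_g\otimes\mathcal K_h\to\mathcal K_{gh}$ is
$$(u\otimes f)(u'\otimes f')=(u\wedge gu')\otimes(f*f').\tag{6}$$
Let $\mathcal K_g^0$ be the same complex over $\mathbb C[[\hbar]]$. Modulo $\hbar$, its differential at the point $v$ is wedge product with $(1-g)v$.

Put $V_g=(1-g)V$. Let $\mathrm{vol}_g\in\Lambda^{2a(g)}V_g$ be the symplectic volume element. It is a cocycle in $\mathcal K^0_g$. The next lemma is a sheaf version of the computation in [AFLS].

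**Lemma 3.2.** *The complex $\mathcal K_g^0$ is exact off $V^g$. Moreover $\mathcal K_g\cong\Bbbk_{V^g}[-2a(g)]$, with generator $\mathrm{vol}_g$.*

*Proof.* Sections over a polydisc are $\hbar$-complete and torsion free, so quasi-isomorphisms can be checked modulo $\hbar$. Off $V^g$, the reduction is exact on small polydiscs.

On a polydisc centred on $V^g$, consider the subcomplex $\mathrm{vol}_g\wedge\Lambda^\bullet V^g\otimes\mathcal O_{V^g}[[\hbar]]$. Its inclusion is a quasi-isomorphism modulo $\hbar$. The form $\omega$ identifies it with the shifted de Rham complex of $V^g$, with differential $\hbar d$. Now invert $\hbar$. ∎

Set
$$\sigma_g=\lambda^{a(g)}\det(1-g\,|\,V_g)^{1/2}\,\mathrm{vol}_g.\tag{7}$$
The determinant is positive, and we take its positive square root; compare [NS]. The universal constant $\lambda\in\Bbbk^\times$ is fixed in §5.

Using (5) and the generators $\sigma_g$, we identify $C(W^G,\mathcal A_X)$ with $\mathcal I$. So (4) becomes a morphism $\Psi:\mathcal R\to\mathcal I$.

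**Proposition 3.3.** *Every resolved orbifold carries an isomorphism $\Phi:\mathcal I\to\mathcal R$ with the following properties.*

1. *On a linear model, $\Phi=\Psi^{-1}$.*
2. *$\Phi$ is compatible with products and with local analytic isomorphisms of resolved orbifolds.*
3. *On the untwisted summand $\Bbbk_X$ we have $\Phi=\pi^*$. The composite $\pi_*\Phi$ is the projection onto that summand.*

*Proof.* Start with a linear model. The untwisted component of $\Psi$ is the identity over $X^{\rm reg}$, so it equals $\pi_*$. Since $\Psi$ is multiplicative, the perfect Poincaré pairing $\mathcal R\otimes\mathcal R\to\Bbbk_X$ factors through $\Psi\otimes\Psi$. Hence $\Psi$ is split injective. The stalks of $\mathcal R$ and $\mathcal I$ have equal dimensions by (E1), so $\Psi$ is an isomorphism. It is also unital, which gives (3).

By uniqueness in Proposition 3.1, $\Psi$ is compatible with linear symplectic isomorphisms. It is compatible with products for the same reason: the external product of cochains preserves units and sends $\sigma_g\boxtimes\sigma_{g'}$ to $\sigma_{(g,g')}$.

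Next let $H=G_v$. Near $v$, the map $V/H\to V/G$ is an isomorphism and identifies the resolutions and their quantizations. Under (5), restriction from $W^H$ to $W^G$ is the inclusion of the summands with $g\in H$. The other summands are acyclic near $v$. So the morphisms $\Psi$ for $G$ and for $H$ agree near $v$.

By (3), $\Phi$ is a combination of irreducible components, so the connected group $L$ preserves it. Therefore $\Phi$ is independent of $\omega$ and is preserved by all linear isomorphisms of models.

Finally, an equivariant change of chart $\psi$ fixing the origin is joined to its linear part by the family $\psi(sv)/s$. This family lifts to the resolutions by (2), and the coefficients of the transported cycle are constant in $s$. So $\psi$ preserves $\Phi$, and the local cycles glue. The result is a combination of components of $I\times_XY$, hence algebraic. ∎

## 4. A universal formula for the product

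Put $Z=I\times_XI\times_XI$. Pull $\Phi$ back to $I\times I\times I\times Y$ in the three possible ways and take the refined intersection product. It is supported on $Z\times_XY$. Its push-forward is a class $\mu\in A_*(Z)$, representing the operation
$$(\alpha,\beta)\mapsto\Phi^t(\Phi\alpha\cdot\Phi\beta).$$
Let $\mu^{\rm orb}\in A_*(Z)$ be the push-forward of $e(R)$ from $I^2$. We will show that $\mu=\mu^{\rm orb}$ when $\mathcal X$ has a nondegenerate 2-form.

Let $\tau=(V,G,Y)$ be a type. A class function on $G$ is a locally constant function on the inertia stack. For a triple $\mathbf x=(x_1,x_2,x_3)$ of class functions, put
$$F_\tau(\mathbf x)=p^*\pi_*(\Phi x_1\cdot\Phi x_2\cdot\Phi x_3)\in A^*_L(V)=A^*(BL).$$
Define $Q_\tau(\mathbf x)\in A^*(BL)[e(V)^{-1}]$ recursively by
$$F_\tau(\mathbf x)=\sum_{H\text{ parabolic}}e(V_H)\,Q_{\tau_H}(\mathbf x|_H).\tag{8}$$
The terms on the right are pulled back along $L\to GL(V_H)^H$.

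For $\mathbf g=(g_1,g_2,g_3)$, write $\mathbf x(\mathbf g)=\prod_j x_j(g_j)$, and let $V^{\mathbf g}$ be the common fixed space. The orbifold analogues of $F_\tau$ and $Q_\tau$ are
$$F^{\rm orb}_\tau(\mathbf x)=\sum_{g_1g_2g_3=1}\mathbf x(\mathbf g)\,e(R_{\mathbf g})\,e(V/V^{\mathbf g}),\qquad Q^{\rm orb}_\tau(\mathbf x)=\sum_{\substack{g_1g_2g_3=1\\V^{\mathbf g}=0}}\mathbf x(\mathbf g)\,e(R_{\mathbf g}).$$
They also satisfy (8), as one sees by grouping triples according to $V^{\mathbf g}$.

For a resolved orbifold, let $\mathcal P$ be the stack of tuples $(x,H,c_1,c_2,c_3)$. Here $H$ is a parabolic subgroup of the stabilizer of $x$, and the $c_j$ are conjugacy classes of $H$. Over a chart, $\mathcal P$ is a disjoint union of subspaces $V^H$. So it is smooth, and it is finite and unramified over $\mathcal X$. It has a natural proper map $\rho$ to the coarse space of $Z$.

Each component of $\mathcal P$ has a type $\tau$. The structure group of its normal bundle $N$ is contained in $\operatorname{Aut}(\tau)\subset GL(V)$, whose identity component is $L$. Suppose $Q_\tau$ has no denominator. Its value on the indicator functions of $c_1,c_2,c_3$ is then a characteristic class of $N$, because $Q_\tau$ is $\operatorname{Aut}(\tau)$-equivariant. Denote the resulting class on $\mathcal P$ by $Q(N)$.

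The map $I^2\to\mathcal P$ that sends a triple to the smallest parabolic subgroup containing it, with the three conjugacy classes, is finite étale. Pushing forward along it gives
$$\mu^{\rm orb}=\rho_*Q^{\rm orb}(N).\tag{9}$$

**Theorem 4.1.** *Each $Q_\tau$ takes values in $A^*(BL)$. For every resolved orbifold, $\mu=\rho_*Q(N)$.*

*Proof.* We prove both statements by induction on a bound $r$ for the orders of the groups. The case $r=1$ is trivial.

Let $S\subset\mathcal X$ be the smooth closed substack where the stabilizer has order $r$. Let $\mathcal P_r\subset\mathcal P$ be the part with $|H|=r$. It is finite étale over $S$, and its coarse space is that of the reduced preimage of $S$ in $Z$. Let $\nu(\mathcal X)$ be $\mu$ minus the contributions of the components of $\mathcal P$ with $|H|<r$. We must show that $\nu(\mathcal X)$ is the contribution of $\mathcal P_r$.

Let $\mathcal D\to\mathbb A^1$ be the deformation of $\mathcal X$ to the normal bundle $N$ of $S$, with its $\mathbb G_m$-action. Formula (2) makes $\mathcal D$ an equivariant resolved orbifold. In linearizing charts, both $\mathcal D$ and its resolution are products of a linear model with $\mathbb A^1$. So $\Phi$ and $\nu$ commute with restriction to the fibres.

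Apply the induction hypothesis to the Borel constructions of $\mathcal D\setminus(S\times\mathbb A^1)$. It shows that the equivariant class $\nu(\mathcal D)$ vanishes off $S\times\mathbb A^1$. Hence this class is the push-forward of some
$$b(t)\in A_*^{\mathbb G_m}(\mathcal P_r\times\mathbb A^1)=A_*(\mathcal P_r)[t].$$
Restricting to the fibres over $1$ and $0$ gives
$$\nu(\mathcal X)=\rho_*b(0),\qquad \nu(N)=\rho_*b(t).$$

On coarse spaces there is a finite map $Z(N)\to N\times_S\mathcal P_r$. It records the three conjugacy classes in the stabilizer of the base point. Push the second equality forward along this map. The right side becomes $e(N)\,b(t)$.

To compute the left side, work over a component of $S$ of type $\tau$. The orbifold $N$, its resolution and its cycle $\Phi$ are obtained from the family $[V/\operatorname{Aut}(\tau)]\to B(\operatorname{Aut}(\tau)/G)$ by base change to the coarse space of $S$. So the left side is a characteristic class of $N$, and it can be computed $L$-equivariantly on $V$. We obtain
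$$e(N)\,b(t)=\Big(F_\tau-\sum_{H\ne G}e(V_H)Q_{\tau_H}\Big)(N)\quad\text{in }A_*(\mathcal P_r)[t].\tag{10}$$
All characteristic classes here are $\mathbb G_m$-equivariant. The expression in parentheses is $e(V)Q_\tau$.

First take for $\mathcal X$ the Borel constructions of $[V/G]$ with respect to $L$, and put $t=0$. Then (10) shows that the expression in parentheses is divisible by $e(V)$ in the domain $A^*(BL)$. So $Q_\tau$ has no denominator.

For general $\mathcal X$, the class $e(N)$ is monic in $t$ up to sign, so it is not a zero divisor. Thus (10) gives $b(t)=Q_\tau(N)$. Putting $t=0$ completes the induction. ∎

Fix an invariant symplectic form on $V$ and a maximal torus $T$ of $L\cap Sp(V)$. Our remaining local task is the following.

**Theorem 4.2.** *For every type, $Q_\tau|_T=Q^{\rm orb}_\tau|_T$.*

We first reduce to two cases. Decompose $V$ as an orthogonal sum of minimal nondegenerate $G$-submodules $V_i$. Each reflection acts nontrivially on exactly one summand. So $G=\prod G_i$ by (E1), and $\tau$ is a product of types by Lemma 2.1. The groups $L$ and $T$ and the parabolic subgroups are then products. The classes $F$ and $F^{\rm orb}$ are multiplicative, and hence so are $Q$ and $Q^{\rm orb}$. Thus the theorem for the factors implies it for $\tau$.

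A minimal nondegenerate module has one of two forms.

- **(a)** $V=\mathfrak h\oplus\mathfrak h^*$, with irreducible Lagrangian summands. Then $T=\mathbb G_m$, acting with weights $1$ and $-1$.
- **(b)** $V$ is irreducible. Then $T$ is trivial, and only the constant term of $Q_\tau$ matters.

In §5 we prove $F_\tau|_T=F^{\rm orb}_\tau|_T$ in case (a). There $e(V)|_T\neq0$, so (8) gives the theorem for $\tau$ once it is known for proper parabolic subgroups. In §6 we prove that the constant terms of $Q_\tau$ and $Q_\tau^{\rm orb}$ always agree. Theorem 4.2 then follows by induction on $|G|$. Since $A^*(BT)=H^*(BT)$, both computations can be made in cohomology.

## 5. Singularities with a torus action

**Proposition 5.1.** *For a suitable universal $\lambda$, we have $F_\tau|_T=F^{\rm orb}_\tau|_T$ in case (a).*

*Proof.* Let $J$ be an affine variety that is an affine bundle over $\mathbb P^m$, with $m$ large. Let $\mathcal L$ be the pull-back of $\mathcal O(1)$, put $t=c_1(\mathcal L)$, and let $N$ be the total space of $\mathfrak h\otimes\mathcal L$.

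A connection on $\mathcal L$ identifies $T^*N$ with the associated $V$-bundle over $T^*J$. So $X=T^*N/G$ has a resolution $Y_N$ with fibres $Y$. On this resolved orbifold, the class $p^*\pi_*(\Phi x_1\cdot\Phi x_2\cdot\Phi x_3)$ is $F_\tau(\mathbf x)|_T$ modulo $t^{m+1}$.

Quantize $T^*N$ by formal symbols, composed as the operators $f(z,\hbar\partial_z)$. Local coordinates on $J$ and a trivialization of $\mathcal L$ identify this quantization equivariantly with the Moyal one. So §3 applies, with $W$ the algebra of algebraic differential operators on $N$ and $B=W^G$.

The sheaf $\mathcal W$ acts on $\mathcal O=\mathcal O_N[[\hbar]][\hbar^{-1}]$, placed on the zero section. Consider the sheaf of $W$-bimodules
$$\mathcal M=\operatorname{Hom}_\Bbbk(\Bbbk[N],\mathcal O).$$
The complex $C(W,\mathcal M_g)$ computes the de Rham complex of $\mathcal O$. Its only cohomology sheaf is $\Bbbk_N$, generated by $m_g:f\mapsto f\circ g^{-1}$. By (5), the hypercohomology of $C(B,\mathcal M)$ is therefore the group ring $H^*(N)[G]$.

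The complex $C(B,\mathcal M)$ is a left module over $C(B,\mathcal W)$. So $H^*(Y_N)$ acts on $H^*(N)[G]$ through $\Psi_B$. This action commutes with $H^*(N)$. It also commutes with right multiplication by $G$, which comes from the action of $G$ on $\Bbbk[N]$. Hence it is left multiplication through a ring homomorphism
$$\Theta:H^*(Y_N)\to H^*(N)[G].$$
This homomorphism comes from a morphism $\Theta:\mathcal R\to\bigoplus_gp_*\Bbbk_N$, namely the action on $m_1$.

*Claim.* The morphism $\Theta\Phi$ is the restriction to invariants of the direct sum of the maps
$$c_g\cdot\mathrm{Gysin}:\ \Bbbk_{(T^*N)^g}[-2a(g)]\to\Bbbk_{N^g}[-2a(g)]\to\Bbbk_N,\qquad c_g=e^{\pi i\operatorname{age}(g|\mathfrak h^*)}.$$

We have $\dim(I_a\times_XN)\le\dim N-a$. As in (3), the negative Ext sheaves vanish, so the claim is local.

Choose an affine open set $U\subset J$ with a trivialization of $\mathcal L$ and an étale map to $\mathbb A^j$. Functions and differential operators on both $N$ and $\mathfrak h\times\mathbb A^j$ pull back to $\mathfrak h\times U$. The induced restrictions of cochains respect (4) and the generators $m_g$. So we may replace $N$ by the vector space $\mathfrak h\times\mathbb A^j$.

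Now $\Phi=\Psi^{-1}$, and we must compute the image of $\sigma_g$ under $C(W,\mathcal W_g)\to C(W,\mathcal M_g)$. Diagonalize $g$. By compatibility with external products, it is enough to treat $N=\mathbb C$, with coordinate $z$, momentum $\xi=\hbar\partial_z$, and $g$ acting by $\zeta=e^{2\pi i\alpha}$ for $0<\alpha<1$.

Evaluation at $1\in\Bbbk[z]$ identifies the target with the two-term complex $\hbar\partial_z:\mathcal O\to\mathcal O$. The map from $\mathcal K_g$ sends a 0-cochain $f$ to $f\cdot1$ and a 1-cochain $\varphi$ to $\varphi(\xi)\cdot1$. On $N\setminus0$, the cocycle $\mathrm{vol}_g$ is, up to a universal sign, the coboundary of the cochain
$$\varphi(z)=0,\qquad \varphi(\xi)=\frac1{(1-\zeta)z}.$$
Taking the residue, we see that $\mathrm{vol}_g$ maps to $c(1-\zeta)^{-1}[0]\in H^2_{\{0\}}(N)$, where $c\in\Bbbk^\times$ is independent of $\zeta$.

**We fix $\lambda=i/c$.** By (7), the coefficient for $\sigma_g$ is then
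$$\frac{i\,|1-\zeta|}{1-\zeta}=e^{\pi i(1-\alpha)}.$$
This proves the claim.

It follows that $\Theta(\Phi x)=\sum_gx(g)\,c_g\,t^{a(g)}\,g$. By Proposition 3.3(3), it also follows that the coefficient of $1\in G$ in $\Theta$ is $p^*\pi_*$. Hence
$$F_\tau(\mathbf x)|_T=\sum_{g_1g_2g_3=1}\mathbf x(\mathbf g)\,(-1)^{\sum_j\operatorname{age}(g_j|\mathfrak h^*)}\;t^{\sum_ja(g_j)}.$$
By (1), the $T$-module $R_{\mathbf g}\oplus V/V^{\mathbf g}$ has dimension $\sum_ja(g_j)$. Its weights are $\pm1$, and the weight $-1$ occurs $\sum_j\operatorname{age}(g_j|\mathfrak h^*)$ times. So the right side is $F^{\rm orb}_\tau(\mathbf x)|_T$. ∎

In particular, Theorem 4.2 holds for $\mathbb C^2/\{\pm1\}$ and for its powers.

## 6. The constant term

Let $\tau$ be any type, with $\dim V=2n$. We write $Q_\tau(\mathbf x)(0)$ for the constant term of $Q_\tau(\mathbf x)$.

### 6.1. A residue

By Lemma 3.2, $\sigma_g$ is a class with support in $V^g$. So for $g_1g_2g_3=1$ there is a product
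$$\sigma_{g_1}\sigma_{g_2}\sigma_{g_3}\in H^{2\sum a(g_j)}_{V^{\mathbf g}}(V,\Bbbk).$$
It is a multiple of $[V^{\mathbf g}]$. For degree reasons it vanishes unless $\sum a(g_j)=\operatorname{codim}V^{\mathbf g}$, that is, unless $R_{\mathbf g}=0$.

**Lemma 6.1.** *If $V^{\mathbf g}=0$ and $R_{\mathbf g}=0$, then $\sigma_{g_1}\sigma_{g_2}\sigma_{g_3}=\kappa_n[0]$, where $\kappa_n\in\Bbbk$ depends only on $n$.*

*Proof.* Put $E=V_{g_1}\oplus V_{g_2}\oplus V_{g_3}$. It has dimension $4n$ and volume element $\mathrm{vol}_E=\bigwedge_j\mathrm{vol}_{g_j}$. Put $\gamma_1=1$, $\gamma_2=g_1$, $\gamma_3=g_1g_2$, and define
$$s:V\to E,\quad s(v)=\big((1-g_j)v\big)_j,\qquad\quad m:E\to V,\quad m(u)=\sum_j\gamma_ju_j.$$
Then $ms=0$ and $s$ is injective.

*Step 1: a determinant.* The Wall form on $V_g$ is defined by $\beta_g((1-g)v,u)=\omega(v,u)$. It satisfies $\beta_g(u,(1-g)v)=-\omega(u,gv)$. On $E$ put
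$$\beta(u,u')=\sum_j\beta_{g_j}(u_j,u_j')+\sum_{i<j}\omega(\gamma_iu_i,\gamma_ju_j').$$
This form is block triangular. In symplectic bases of the summands, its determinant is $\prod_j\det(1-g_j|V_{g_j})^{-1}$. Using $\sum_{i<j}\gamma_i(1-g_i)=1-\gamma_j$ and $\sum_{j>i}\gamma_j(1-g_j)=\gamma_ig_i-1$, we find
$$\beta(sv,u)=\omega(v,mu),\qquad \beta(u,sv)=-\omega(mu,v).\tag{11}$$
Hence $m$ is surjective, and $0\to V\to E\to V\to0$ is exact.

Choose a section $s'$ of $m$. Let $\Delta$ be the determinant of $(s,s'):V\oplus V\to E$ with respect to the volume elements; it does not depend on $s'$. By (11), the pull-back of $\beta$ to $V\oplus V$ has determinant $1$. Thus $\Delta^2\det\beta=1$.

The group $G$ lies in a maximal compact subgroup of $Sp(V)$, so it preserves a quaternionic Hermitian structure compatible with $\omega$. The maps $s$ and $m$ are quaternion-linear, and we may choose $s'$ quaternion-linear. An invertible quaternionic matrix has positive complex determinant. Therefore
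$$\Delta=\prod_j\det(1-g_j|V_{g_j})^{1/2}.\tag{12}$$

*Step 2: reduction modulo $\hbar$.* The product of the classes $\mathrm{vol}_{g_j}$ is already defined in $H^{4n}_{\{0\}}(V,\mathcal K_1^0)$. We have $\mathcal K_1^0\cong(\Omega_V^\bullet[[\hbar]],\hbar d)$. Integrating a compactly supported Dolbeault representative of the product gives a series $w(\hbar)\in\mathbb C[[\hbar]]$. After inverting $\hbar$, the integral of $[0]$ is nonzero and depends only on $n$.

For $c\in\mathbb C^\times$, let $c$ act on $\Lambda^jV\otimes\mathcal W^0$ by
$$u\otimes f(v,\hbar)\mapsto c^{-j}u\otimes f(cv,c^2\hbar).$$
This action respects differentials and products. It multiplies our class by $c^{-4n}$. By change of variables, it replaces the integral $w(\hbar)$ by $c^{-4n}w(c^2\hbar)$. So $w$ is constant, and we can compute it modulo $\hbar$.

*Step 3.* The Koszul complex of the tautological section on a vector space $E'$ has cohomology $\Lambda^{\rm top}E'$, supported at the origin. A volume element of $E'$ thus defines a class with support at the origin. These classes are compatible with direct sums.

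Modulo $\hbar$, the class $\mathrm{vol}_g$ is the image of the pull-back of such a class along $1-g:V\to V_g$. By (6), the triple product is obtained by pulling back the class of $\mathrm{vol}_E$ along $s$ and applying $\Lambda^\bullet m$. So $w$ depends only on $(E,s,m,\mathrm{vol}_E)$, and it is linear in $\mathrm{vol}_E$.

Under $(s,s')$, these data become the standard inclusion and projection for $V\oplus V$, with $\Delta^{-1}$ times the standard volume element. Hence $w\Delta$ depends only on $n$. The lemma follows from (7) and (12). ∎

### 6.2. A non-Hausdorff test space

Take one copy $V_{(H)}$ of $V$ for each parabolic subgroup $H$. Glue $V_{(H)}$ to $V_{(H')}$ by the identity along the open set $\{v:H\cap G_v=H'\cap G_v\}$. The result is a non-Hausdorff complex manifold
$$M=\{(v,K):K\subset G_v\text{ parabolic}\},$$
with a local isomorphism $q:M\to V$. The chart $V_{(H)}$ consists of the points $(v,H\cap G_v)$. For $n=1$, $M$ is a plane with a doubled origin.

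Let $M^K=\{(v,K'):K\subset K'\}$. This is a closed submanifold. It meets $V_{(H)}$ in $V^K$ if $K\subset H$, and it misses $V_{(H)}$ otherwise. Let $\mathbb G_m$ act on $M$ by dilation.

**Lemma 6.2.** *The classes $[M^K]$ form a basis of the sheaf cohomology $H^*(M)$, and a $\Bbbk[t]$-basis of $H^*_{\mathbb G_m}(M)$.*

*Proof.* Add the charts one at a time, in an order refining inclusion. Adding $V_{(K)}$ adds one closed submanifold. It is the affine space $V^K$, and its closure in $M$ is $M^K$. By excision, each step has the usual Gysin sequence. These sequences break into short exact sequences, because all groups lie in even degrees. ∎

This resembles the cohomology of the matroid Schubert varieties in [HW]. The useful feature is that the class of the point $M^G$ is nonzero.

**Proposition 6.3.** *For every type, $Q_\tau(\mathbf x)(0)=Q^{\rm orb}_\tau(\mathbf x)(0)$.*

*Proof.* We glue the quotients $V/H$ in a similar way, and compute one class on $M$ twice.

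Write $H_v=H\cap G_v$. Let $\widehat X$ be the étale groupoid whose space of objects is $\bigsqcup_HV/H$. Its arrows are the germs $(V/H,v)\to(V/H',\gamma v)$ induced by elements $\gamma\in G$ with $\gamma H_v\gamma^{-1}=H'_{\gamma v}$. A sheaf on $\widehat X$ means an equivariant sheaf on the space of objects. The quotient maps $V_{(H)}\to V/H$ define a morphism $p:M\to\widehat X$.

By (2), the arrows lift to the resolutions $Y_H$. This gives $\pi:\widehat Y\to\widehat X$. The arrows preserve the quantizations by Proposition 3.1. So $\mathcal R$, $\mathcal I$ and $\mathcal A_X$ are defined on $\widehat X$. The morphisms $\Phi$ and $\pi_*$ glue, by Proposition 3.3 and the vanishing of negative Ext sheaves.

A class function $x$ on $G$ defines a cohomology class of $\mathcal I$, given by $x|_H$ on $V/H$. Consider
$$\eta=p^*\pi_*(\Phi x_1\cdot\Phi x_2\cdot\Phi x_3)\in H^*(M).$$

*First computation.* The same construction on the Borel spaces for dilation gives an equivariant lift of $\eta$. Write this lift as $\sum_K\eta_K(t)[M^K]$. Restricting to $V_{(H)}$ gives
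$$\sum_{K\subset H}\eta_K(t)\,t^{\dim V_K}=F_{\tau_H}(\mathbf x|_H)\big|_{\mathbb G_m}.$$
These are the equations (8), restricted to the scalars. Hence $\eta_K=Q_{\tau_K}(\mathbf x|_K)|_{\mathbb G_m}$. So the coefficient of $[M^G]$ in $\eta$ is $Q_\tau(\mathbf x)(0)$.

*Second computation.* The algebra $B=W^G$ maps to the sections of $\mathcal A_X$ on every chart, invariantly under all arrows. So (4) and (5) give a ring homomorphism
$$\Xi:H^*(\widehat Y)\to H^*\big(\widehat X,C(B,\mathcal A_X)\big)\to\bigoplus_{g\in G}H^*(M,q^{-1}\mathcal K_g).$$

On the chart $V/H$, (5) identifies $C(B,\mathcal A_X)$ with
$$\Big(\bigoplus_{g\in G}p_*\Bbbk_{V^g}[-2a(g)]\Big)^H.$$
This identification is global on $\widehat X$, since (5) is an equivariant map of complexes and the part with a fixed value of $a(g)$ has a single cohomology sheaf.

By naturality for $W^G\subset W^H$, the morphism $\Psi_B\Phi$ is, on this chart, the inclusion of the summands with $g\in H$. The negative Ext sheaves between these complexes vanish as in (3), because $\operatorname{codim}(V^g\cap V^h)\ge a(g)+a(h)$. So this description holds globally. It has two consequences.

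- The component of $\Xi$ at $g=1$ is $p^*\pi_*$.
- We have $\Xi(\Phi x)=\sum_gx(g)\sigma_g^M$. Here $\sigma_g^M$ is the part of $q^*\sigma_g$ supported on $M^g=\{(v,K):g\in K\}$, which is open and closed in $q^{-1}(V^g)$.

It follows that
$$\eta=\sum_{g_1g_2g_3=1}\mathbf x(\mathbf g)\,\sigma^M_{g_1}\sigma^M_{g_2}\sigma^M_{g_3}.$$

Fix $\mathbf g$, and let $K$ be the smallest parabolic subgroup containing it. The corresponding product has support in $\bigcap_jM^{g_j}=M^K$. On a neighbourhood of $M^K$ it equals $q^*(\sigma_{g_1}\sigma_{g_2}\sigma_{g_3})$. By excision, it is therefore a scalar multiple of $[M^K]$.

So only triples with $V^{\mathbf g}=0$ contribute to the coefficient of $[M^G]$. By Lemma 6.1, this coefficient is $\kappa_nQ^{\rm orb}_\tau(\mathbf x)(0)$.

*Comparison.* We have shown that
$$Q_\tau(\mathbf x)(0)=\kappa_n\,Q^{\rm orb}_\tau(\mathbf x)(0)$$
for every type of dimension $2n$. Now take the type $(\mathbb C^2/\{\pm1\})^n$, and let $\mathbf x$ consist of the indicator functions of $-1,-1,1$. Then $Q^{\rm orb}_\tau(\mathbf x)=1$, and $Q_\tau(\mathbf x)(0)=1$ by §5. Hence $\kappa_n=1$. ∎

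This completes the proof of Theorem 4.2.

## 7. Proof of the main theorems

*Proof of Theorem A.* The 2-form on $\mathcal X$ restricts to an $H$-invariant symplectic form on the normal bundle of each component of $\mathcal P$. So the structure group of that bundle reduces to a subgroup of $\operatorname{Aut}(\tau)\cap Sp(V)$ of finite index. With coefficients in $\Bbbk$, a characteristic class for such a group is determined by its restriction to the maximal torus $T$. Theorems 4.1 and 4.2, together with (9), now give
$$\mu=\mu^{\rm orb}\quad\text{in }A_*(I\times_XI\times_XI).\tag{13}$$

Restrict (13) to the untwisted sector in the first factor. There $\Phi$ is the graph of $\pi$, and $R=0$. We obtain $\Phi^t\Phi=\iota$ as correspondences over $X$.

Hence $\Phi\iota\Phi^t$ is an idempotent in $A_d(Y\times_XY)=\operatorname{End}(\mathcal R)$. It is the identity, because $\Phi$ is an isomorphism of complexes. Thus $\iota\Phi^t$ is a two-sided inverse of $\Phi$. Equation (13) then says, as an identity of correspondences, that
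$$\Phi^{-1}(\Phi\alpha\cdot\Phi\beta)=\alpha\star\beta.$$
Also $\Phi(1)=1$, and $\Phi$ raises codimension by $a$ on $I_a$. This proves all the assertions with coefficients in $\Bbbk$.

Finally, $\Phi$ has finitely many coefficients. Consider the conditions (13) and $\Phi\iota\Phi^t=\mathrm{id}$, together with the condition on the untwisted sector. Expanded in bases of the rational Chow groups, they are polynomial equations over $\mathbb Q$ in these coefficients. They have a solution in $\Bbbk$, so they have one in $\overline{\mathbb Q}$ by the Nullstellensatz. ∎

*Proof of Theorem B.* The symplectic form on $Y$ gives one on $X^{\rm reg}$. The fixed loci have codimension at least two, so the form extends to $\mathcal X$ and remains nondegenerate.

The map $\pi$ is locally projective. Indeed, over a small Stein chart we have $H^1(\mathcal O_Y)=H^2(\mathcal O_Y)=0$. After shrinking the chart, a small rational perturbation of the Kähler class is therefore a multiple of the class of a positive line bundle.

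Sections 2 and 3 use only local projectivity, so they produce an analytic cycle $\Phi$. The proof of Theorem 4.1 uses refined intersections, proper push-forward, homotopy invariance and the localization sequence. It applies with Borel–Moore homology in place of $A_*$; the resolution of $\mathcal D$ is glued from the local formulas (2).

The types are algebraic by Lemma 2.1, so Theorem 4.2 applies to them. Thus (13) holds in Borel–Moore homology, and we conclude as above. ∎
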